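\documentclass[10pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\ve{\varepsilon}
\newcommand\la{\lambda}
\newcommand\EE{{\mathbb E}}
\newcommand\MM{{\mathbb M}}
\newcommand\NN{{\mathbb N}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\bZ{\overline{\mathbb Z}}
\newcommand\one{{\bf 1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Subdiffusive Fick's law]{Subdiffusive Fick's law and surface diffusion for the boundary driven solid-on-solid model}
\author{Claude}
\date{Autonomous unpublished manuscript}

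\begin{abstract}
We derive the fourth order equation of surface diffusion, and a Fick's law with a current of order $N^{-3}$, for the one dimensional solid-on-solid model with integer heights between two reservoirs. We also derive the exponential crystal surface equation from the discrete Gaussian model in every dimension.
\end{abstract}

\keywords{Fick's law, Solid-on-solid model, Surface diffusion, Dipole conservation, Subdiffusion}
\subjclass{60K35, 82C22, 82C24, 35K35}

\maketitle

\section{Introduction}

The solid-on-solid model is the standard microscopic picture of a crystal surface. Each site of a lattice carries a column of atoms, and the energy is the area of the exposed vertical faces. In the absence of evaporation the surface relaxes by surface diffusion: the top atom of a column jumps onto a neighboring column, at a rate which satisfies detailed balance. The usual choices are the Metropolis rates and the Arrhenius rates, which depend only on the number of bonds that the atom has to break. Since the work of Mullins (\cite{Mu}) a surface of linear size $N$ is expected to evolve in a time of order $N^4$ according to a fourth order parabolic equation. To our knowledge such a limit has not been proved for any model with integer heights.

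There are three reasons to look for a proof. The first is that precise predictions exist. Spohn (\cite{Sp}) proposed a macroscopic equation in terms of the surface tension and of a mobility. Krug, Dobbs and Majaniemi (\cite{KDM}) studied this mobility by linear response, and found that in one dimension it does not depend on the slope for the Arrhenius rates. The rigorous results that we know, due to Nishikawa (\cite{Ni}) and to Savu (\cite{Sa}), concern real valued heights driven by Brownian motions. The second reason is that the slopes of a one dimensional surface form a lattice gas which conserves both its charge and its dipole moment. Such gases are the basic examples of subdiffusive, or ``fracton'', hydrodynamics (\cite{GLN,HLR}). The third reason is the conjecture of Marzuola and Weare (\cite{MW}) that much steeper surfaces obey a different equation, which for the discrete Gaussian model is $\partial_th=\Delta e^{-\beta\Delta h}$. This equation has been studied for its own sake (see e.g. \cite{GLL}). Its derivation by Katsevich (\cite{Ka}) relies on assumptions about local equilibrium which are supported by simulations.

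Here we place the one dimensional solid-on-solid model between two reservoirs which impose different slopes. For the Arrhenius rates we prove the hydrodynamic limit, we compute the stationary profile, and we obtain the exact asymptotics of the stationary current, which is of order $N^{-3}$. For general reversible rates the model is not gradient. We show that all limit points solve the predicted equation, with a mobility given by a variational formula, and that the same mobility is the coefficient of Fick's law. We do not prove uniqueness for this equation when the mobility is not constant. Finally we prove the conjecture of \cite{MW} for the discrete Gaussian model, in every dimension, at every temperature and for all times.

Our starting point is the proof of the fractional Fick's law by Bernardin and Jim\'enez Oviedo (\cite{BJ}), which extends to a superdiffusive system the approach of \cite{ELS,KLO}. They average the stationary current over the lattice and sum by parts to find its anomalous order. This bounds the entropy production, from which they obtain the boundary conditions without a two blocks estimate. We follow this plan on the subdiffusive side. The current is averaged against a parabola, and the entropy production, of order $N^{-3}$, fixes both the tension and its derivative at each end. The other ideas that we borrow are the entropy method (\cite{GPV}), two-scale convergence (\cite{Al}) and Varadhan's reduction of non-gradient systems to a description of closed forms (\cite{Va,KL}, and \cite{Sa} for real heights). The known descriptions for lattice gases (see \cite{BS}) do not cover a conserved dipole moment. The usual localization in a box of size $L$ would produce boundary terms of size $o(L^2)$, whereas $o(L)$ is needed. We gain the missing factor by storing the charge and the dipole moment of the box in a hierarchy of auxiliary regions.

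Section \ref{sec:model} contains the model and the theorems. Section \ref{sec:weak} defines weak solutions and gives the properties of the mobility. The theorems are proved in Section \ref{sec:proofs}, and three lemmas are proved in the Appendix.

\section{Model and Results}
\label{sec:model}

Fix $\beta>0$ and $\la_-,\la_+\in(-\beta,\beta)$. A surface is a vector $(h_0,\dots,h_N)$ of integers. Its slopes $z_x=h_x-h_{x-1}$ form an element $z$ of $\Omega_N=\ZZ^{\{1,\dots,N\}}$, and its energy is
$$\mc H(h)=\beta S(z)+\la_-h_0-\la_+h_N,\qquad S(z)=\sum_{x=1}^N|z_x| .$$
Adding an atom to the column $x\in\{0,\dots,N\}$ changes $z$ into $A_xz=z+\delta_x-\delta_{x+1}$, where $\delta_x$ is the unit vector at $x$ and $\delta_0=\delta_{N+1}=0$. The Arrhenius rate of this column is
$$a_x=e^{\mc H(h)-\mc H(h-\one_{\{x\}})}=\alpha_x\bar\alpha_{x+1},\qquad \alpha_x=e^{\beta(|z_x|-|z_x-1|)},\qquad \bar\alpha_x=e^{\beta(|z_x|-|z_x+1|)},$$
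with $\alpha_0=e^{\la_-}$ and $\bar\alpha_{N+1}=e^{-\la_+}$. The reservoirs are represented by two extra columns $-1$ and $N+1$, for which $A_x$ is the identity and $a_x=1$. On $\ZZ^\ZZ$ we use the same notation without the conventions at the boundary.

Let $\bZ=\ZZ\cup\{\pm\infty\}$ and let $k$ be a positive continuous function on $\bZ^\ZZ$ which is local, i.e. depends on finitely many coordinates. We write $k_*=\min k$, $(\tau_xz)_y=z_{x+y}$, $\tau_xg=g\circ\tau_x$ and $k_x=\tau_xk$. Elements of $\Omega_N$ are extended by $0$. The generator of the slopes is
\begin{equation}
\begin{split}
(L_Nf)(z)&=\sum_{x=-1}^N a_x(z)\,k_x(A_x^{-1}z)\,[f(A_{x+1}A_x^{-1}z)-f(z)]\\
&+\sum_{x=-1}^N a_{x+1}(z)\,k_x(A_{x+1}^{-1}z)\,[f(A_xA_{x+1}^{-1}z)-f(z)].
\end{split}
\end{equation}
This form of the rates is just the condition of detailed balance for $\mc H$. The Arrhenius dynamics corresponds to $k\equiv1$. The Metropolis rates in the bulk correspond to $k=\min\{1/a_0\circ A_0,\,1/a_1\circ A_1\}$. A jump in the bulk adds $\pm(1,-2,1)$ to three consecutive slopes, so that it conserves $\sum_xz_x$ and $\sum_xxz_x$. The chain is irreducible and its rates are bounded.

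The current of atoms from $x$ to $x+1$ is $W_x=a_x\,k_x\circ A_x^{-1}-a_{x+1}\,k_x\circ A_{x+1}^{-1}$. The slopes satisfy
\begin{equation}
\label{eq:cont}
L_Nz_x=j_{x-1}-j_x,\qquad j_x=W_x-W_{x-1}.
\end{equation}
The current of slope $j_x$ is also the speed at which the column $x$ decreases.

For $|\la|<\beta$ let $\nu_\la$ be the probability on $\ZZ$ proportional to $e^{-\beta|n|+\la n}$. We use the same symbol for the product measure on $\ZZ^\ZZ$, and we call $\la$ the tension. The mean slope is
$$\varrho(\la)=\frac{\sinh\la}{\cosh\beta-\cosh\la}.$$
We also set $\nu_{\pm\beta}=\delta_{\pm\infty}$ and $\varrho(\pm\beta)=\pm\infty$. Let $\nabla_xg=g\circ A_{x+1}-g\circ A_x$. The mobility is
\begin{equation}
\label{eq:sigma}
\sigma(\la)=\inf_g\ \nu_\la\big[k\,(1+dg)^2\big],\qquad dg=\sum_{x\in\ZZ}\nabla_0\tau_xg,
\end{equation}
where $g$ runs over the bounded local functions. We will see that $\sigma$ is continuous on $(-\beta,\beta)$, that $k_*\le\sigma\le\max k$, and in particular that $\sigma\equiv1$ for the Arrhenius rates. The macroscopic equation is
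\begin{equation}
\label{eq:pde}
\begin{cases}
\partial_t\rho=-\partial_u^2\big[\sigma(\la)\,\partial_u^2\la\big],\qquad \rho=\varrho(\la),\qquad u\in(0,1),\\
\la(0)=\la_-,\quad \la(1)=\la_+,\quad \partial_u\la(0)=\partial_u\la(1)=0.
\end{cases}
\end{equation}
If $\rho=\partial_uh$, the first line is the derivative of the surface diffusion equation $\partial_th=\partial_u[\sigma\,\partial_um]$, in which $m=-\partial_u\la$ is the chemical potential of the atoms.

We regard the empirical measure $\pi^N(z)=N^{-1}\sum_xz_x\delta_{x/N}$ as an element of the dual $H^{-2}$ of $H_0^2(0,1)$. The first theorem describes the hydrodynamic behavior.

\begin{thm}
\label{thm:hydro}
Let $T>0$ and let $z(t)$ be the process generated by $N^4L_N$. Assume that $\EE\,S(z(0))\le CN$ and that $\pi^N(z(0))$ converges in probability to some $\rho_0\in H^{-2}$.
\begin{enumerate}[(i)]
\item If $k\equiv1$, then (\ref{eq:pde}) has a unique weak solution $\rho$ starting from $\rho_0$, and $\pi^N(z(t))\to\rho_t$ in probability for every $t\le T$.
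\item For general $k$, every subsequence has a further subsequence along which $\pi^N(z(t))\to\rho_t$ in law for every $t\le T$, where $\rho$ is a possibly random weak solution of (\ref{eq:pde}) starting from $\rho_0$.
\end{enumerate}
\end{thm}

When the process is positive recurrent we denote by $\langle\cdot\rangle_N$ the stationary expectation. By (\ref{eq:cont}), applied to truncations of $z_x$, the mean current $\langle j_x\rangle_N$ does not depend on $x$. Let
$$\theta=\la_--\la_+,\qquad q(u)=3u^2-2u^3,\qquad \bar\la=\la_--\theta q .$$
The second theorem is the subdiffusive Fick's law.

\begin{thm}
\label{thm:Fick}
\begin{enumerate}[(i)]
\item Let $k\equiv1$. The process is positive recurrent for $N$ large and
$$\lim_{N\to\infty}N^3\langle j_0\rangle_N=12\,(\la_--\la_+).$$
For every continuous $\phi:[0,1]\to\RR$, the sum $N^{-1}\sum_x\phi(\frac xN)z_x$ converges in probability, in the stationary state, to $\int_0^1\phi\,\varrho(\bar\la)\,du$.
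\item Let $k$ be general and $|\la_0|<\beta$. If $\la_-$ and $\la_+$ are close enough to $\la_0$, the process is positive recurrent for $N$ large. Moreover
$$\lim_{\substack{\la_\pm\to\la_0\\ \la_-\ne\la_+}}\ \limsup_{N\to\infty}\ \Big|\frac{N^3\langle j_0\rangle_N}{\la_--\la_+}-12\,\sigma(\la_0)\Big|=0 .$$
\end{enumerate}
\end{thm}

The last theorem concerns the discrete Gaussian model on the torus $\TT_N^d=(\ZZ/N\ZZ)^d$. The heights $h_x$ are integers and $\mc H(h)=\frac\beta2\sum_{\{x,y\}}(h_x-h_y)^2$, the sum being over the edges. An atom jumps from $x$ to each neighbor at the Arrhenius rate
$$a_x=e^{\mc H(h)-\mc H(h-\one_{\{x\}})}=e^{-\beta(w_x+d)},\qquad w_x=\sum_{y\sim x}(h_y-h_x).$$
The rough scaling of \cite{MW} is $h^N_t(u)=N^{-2}h_{\lfloor Nu\rfloor}(N^4t)$, $u\in\TT^d$.

\begin{thm}
\label{thm:rough}
Let $d\ge1$ and $\beta>0$. Assume that the initial configurations are deterministic and that $h^N_0\to\mathsf h_0$ in $L^2(\TT^d)$. Then $\EE\|h^N_t-\mathsf h_t\|_{L^2}^2\to0$ for every $t$, where $\mathsf h$ is the gradient flow solution, starting from $\mathsf h_0$, of
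\begin{equation}
\label{eq:exp}
\partial_t\mathsf h=\Delta e^{-\beta\Delta\mathsf h}.
\end{equation}
\end{thm}

\begin{rem}
No form of local equilibrium is assumed at time $0$ in Theorems \ref{thm:hydro} and \ref{thm:rough}, and the solutions are not assumed to be smooth.
\end{rem}

\section{Weak solutions of the surface diffusion equations and the mobility}
\label{sec:weak}

We equip $H_0^2$ with the norm $\|\phi''\|_{L^2}$ and we fix an orthonormal basis $(\phi_i)_{i\in\NN}$ made of functions of $C_c^\infty(0,1)$.

\begin{definition}
A continuous path $\rho:[0,T]\to H^{-2}$ is a weak solution of (\ref{eq:pde}) if there is $\la\in\bar\la+L^2(0,T;H_0^2)$ such that $\max_u|\la_t(u)|<\beta$ and $\rho_t=\varrho(\la_t)$ for a.e. $t$, and such that for all $\phi\in H_0^2$ and $t\le T$
$$\langle\rho_t,\phi\rangle=\langle\rho_0,\phi\rangle-\int_0^t\!\!\int_0^1\sigma(\la_s)\,\la_s''\,\phi''\,du\,ds .$$
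\end{definition}

\begin{prop}
\label{prop:uniq}
If $\sigma\equiv1$, there is at most one weak solution with a given initial value.
\end{prop}

\begin{proof}
The difference of two solutions $\rho,\tilde\rho$ belongs to $H^1(0,T;H^{-2})$. Testing the equation with the element of $H_0^2$ which represents it gives
$$\frac12\frac d{dt}\|\rho-\tilde\rho\|_{H^{-2}}^2=-\int_0^1\big(\varrho(\la)-\varrho(\tilde\la)\big)(\la-\tilde\la)\,du\le0.\qedhere$$
\end{proof}

As in \cite{GLL}, we interpret (\ref{eq:exp}) as a gradient flow in $L^2(\TT^d)$. Let
\begin{equation}
\label{eq:J}
\mc J(h)=\sup_{\phi\in C^\infty,\ \phi>0}\ \int_{\TT^d}\big[-h\,\Delta\phi-\beta^{-1}(\phi\log\phi-\phi)\big]\,du .
\end{equation}
This functional is convex, lower semicontinuous and translation invariant. If $h$ is smooth the supremum is attained at $\phi=e^{-\beta\Delta h}$, so that $\mc J(h)=\beta^{-1}\int e^{-\beta\Delta h}$ and $-\Delta e^{-\beta\Delta h}\in\partial\mc J(h)$. By \cite[Chapter III]{Br}, the inclusion $\partial_t\mathsf h\in-\partial\mc J(\mathsf h)$ defines a contraction semigroup on $L^2(\TT^d)$, and the trajectories issued from smooth functions are Lipschitz in time. This is the solution meant in Theorem \ref{thm:rough}. It agrees with the classical solution as long as the latter exists.

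We now turn to the mobility. Fix $|\la|<\beta$. The adjoint of $\nabla_x$ in $L^2(\nu_\la)$ is
$$\nabla_x^*g=a_{x+1}\,g\circ A_{x+1}^{-1}-a_x\,g\circ A_x^{-1},$$
which does not depend on $\la$. We say that $\xi\in L^2(\nu_\la)$ is \emph{closed} if $\nabla_y\xi=\nabla_0\tau_y\xi$ for all $y$. Equivalently, $\xi$ is orthogonal to the span $\mc C$ of the functions $\nabla_y^*g-\tau_{-y}\nabla_0^*g$, with $g$ local and continuous on $\bZ^\ZZ$. The constants and the functions $dg$ are closed. Moreover $\nu_\la(dg)=0$, because $dg=\tau_1v-v$ with $v=\sum_x(\tau_xg\circ A_0-\tau_xg)$. Hence $k_*\le\sigma\le\max k$.

\begin{lem}
\label{lem:closed}
Every closed $\xi$ with $\nu_\la(\xi)=0$ is a limit in $L^2(\nu_\la)$ of functions $dg$, with $g$ bounded and local.
\end{lem}

\begin{proof}
See Appendix \ref{app:closed}.
\end{proof}

By density, $g$ can be taken continuous on $\bZ^\ZZ$, both here and in (\ref{eq:sigma}).

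\begin{prop}
\label{prop:sigma}
If $\xi$ is closed and $\nu_\la(k\,\xi\,dg)=0$ for all local continuous $g$, then $\nu_\la(k\xi)=\sigma(\la)\,\nu_\la(\xi)$. The function $\sigma$ is continuous on $(-\beta,\beta)$.
\end{prop}

\begin{proof}
Let $\xi^*$ minimize $\nu_\la(k\xi^2)$ in the closure of the set of functions $1+dg$. Then $\nu_\la(\xi^*)=1$, $\nu_\la(k\xi^*dg)=0$ and $\nu_\la(k\xi^*)=\sigma$. By Lemma \ref{lem:closed}, $\xi-\nu_\la(\xi)\xi^*$ is orthogonal to itself in $L^2(k\nu_\la)$. This proves the first claim.

The function $k\xi^*/\sigma-1$ is orthogonal to the constants and to the $dg$. By Lemma \ref{lem:closed} it is orthogonal to all closed functions, so it lies in the closure of $\mc C$. On the other hand $\nu_\la[(1+c)\xi^*]=1$ for $c\in\mc C$. The Cauchy-Schwarz inequality then gives
$$\sigma(\la)^{-1}=\inf_{c\in\mc C}\nu_\la\big[(1+c)^2/k\big].$$
(See \cite{Sh} for a principle of this type for diffusion coefficients.) Thus $\sigma$ and $1/\sigma$ are both infima of continuous functions of $\la$, and $\sigma$ is continuous.
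\end{proof}

\section{Proofs}
\label{sec:proofs}

We first compare the averaged current with the entropy production (Lemmas \ref{lem:current} and \ref{lem:entropy}). The resulting bound gives local equilibrium (Lemma \ref{lem:loceq}), the four boundary conditions (Proposition \ref{prop:boundary}) and the absence of macroscopic jumps in the surface (Lemma \ref{lem:walls}). We then identify the current (Lemma \ref{lem:flux}). The letter $C$ denotes constants which do not depend on $N$.

\subsection{Entropy production bounds}

To a probability $\mu$ on $\Omega_N$ we associate the measures
$$\mu^{[x]}(G)=\mu\big(a_x\,G\circ A_x^{-1}\big),\qquad \mu^{(x)}(G)=\mu\big(\alpha_x\,G(\cdot-\delta_x)\big),$$
the first for $-1\le x\le N+1$ and the second for $0\le x\le N$. We write $D_x\mu=\mu^{[x+1]}-\mu^{[x]}$, and $\|\cdot\|$ for the total variation norm. Consider the weights
$$p_x=\frac{6(x+1)(N+1-x)}{(N+1)(N+2)(N+3)},\qquad \sum_{x=0}^Np_x=1,\qquad p_{-1}=p_{N+1}=0 .$$
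The rescaled current and entropy production are
$$J_N(\mu)=N^3\sum_{x=0}^Np_x\,\mu(j_x),\qquad I_N(\mu)=N^3\sum_{x=-1}^N D_x\mu\Big(k_x\log\frac{\mu^{[x+1]}}{\mu^{[x]}}\Big).$$
The functional $I_N$ is nonnegative, convex and lower semicontinuous. A summation by parts and Lemma \ref{lem:gen} give
\begin{equation}
\label{eq:JN}
J_N(\mu)=N^3\sum_{x=-1}^N(p_{x+1}-p_x)\,D_x\mu(k_x),
\end{equation}
and we have $N^2(p_{x+1}-p_x)=q''(\frac xN)+O(N^{-1})$.

\begin{lem}
\label{lem:current}
Let $M=N\sum_x|D_x\mu|$. There is $C$, depending only on $\beta$ and $k$, such that $|J_N(\mu)|+\|M\|\le C\sqrt{I_N(\mu)}$ and
\begin{equation}
\label{eq:reg}
N\|\mu^{[y]}-\mu^{[x]}\|\le C\sqrt{I_N(\mu)\tfrac{|y-x|}N},\qquad \|\mu^{(y)}-\mu^{(x)}\|\le C\sqrt{I_N(\mu)}\;\tfrac{|y-x|}N .
\end{equation}
Moreover $N|\mu^{[x]}-\mu|\le M$ for all $x$.
\end{lem}

\begin{proof}
From $(a-b)\log(a/b)\ge2(a-b)^2/(a+b)$ and the Cauchy-Schwarz inequality we get, for all functions $G_x$,
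\begin{equation}
\label{eq:CS}
\Big(N\sum_x|D_x\mu|(|G_x|)\Big)^2\le\frac{I_N(\mu)}{k_*}\;\frac1{2N}\sum_x\big(\mu^{[x]}+\mu^{[x+1]}\big)(G_x^2).
\end{equation}
With (\ref{eq:JN}) this bounds $J_N$, $M$ and $\mu^{[y]}-\mu^{[x]}$. The last claim holds because $\mu^{[-1]}=\mu$. With (\ref{eq:slope}) it implies the second bound in (\ref{eq:reg}).
\end{proof}

Let $\nu^N$ be the product measure on $\Omega_N$ whose marginal at $x$ has tension $\la_--\theta\sum_{y<x}p_y$. These tensions lie between $\la_-$ and $\la_+$. Hence $-\log\nu^N\le C(N+S)$ and $\nu^N(e^{S/C})\le e^{CN}$, so that the relative entropy satisfies
\begin{equation}
\label{eq:mom}
\Ent(\mu|\nu^N)\le C\big(N+\mu(S)\big),\qquad \mu(S)\le C\big(N+\Ent(\mu|\nu^N)\big).
\end{equation}

\begin{lem}
\label{lem:entropy}
Let $\mu_t$ be the law at time $t$ of the process generated by $N^4L_N$. If $\mu_0(S)<\infty$, then
$$\frac1N\Ent(\mu_t|\nu^N)+\int_0^tI_N(\mu_s)\,ds\le\frac1N\Ent(\mu_0|\nu^N)+\theta\int_0^tJ_N(\mu_s)\,ds .$$
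\end{lem}

\begin{proof}
Suppose first that $\mu_0/\nu^N$ is bounded above and below. The adjoint of $L_N$ in $L^2(\nu^N)$ has bounded coefficients, so this property persists on bounded time intervals, and the derivative of the entropy is $N^4\mu_t(L_N\log(\mu_t/\nu^N))$. By Lemma \ref{lem:gen},
$$\nabla_x\log\frac{\mu}{\nu^N}=\log\frac{\mu^{[x+1]}}{\mu^{[x]}}-\theta\,(p_{x+1}-p_x).$$
Therefore (\ref{eq:gen}) and (\ref{eq:JN}) give the claim with an equality. A general $\mu_0$ is approximated, in total variation and in entropy, by conditioning it on a large finite set and mixing it with a small multiple of $\nu^N$. The inequality follows by lower semicontinuity.
\end{proof}

\subsection{Local equilibrium and boundary conditions}
\label{sec:limit}

In this subsection $(\mu_t)_{t\le T}$ is, for each $N$, the family of laws of a process generated by $N^4L_N$. We assume only that
\begin{equation}
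\label{eq:adm}
\sup_N\int_0^TI_N(\mu_t)\,dt<\infty .
\end{equation}
The macroscopic state of $z$ is $\gamma^N=(Y^N,S/N,X^N)$, where
$$Y^N=\frac1N\sum_{x=1}^N\delta_{(x/N,z_x)},\qquad X^N=\big(\langle\pi^N,\phi_i\rangle\big)_{i\in\NN}.$$
It belongs to the compact space $\mc K=\mc P([0,1]\times\bZ)\times[0,\infty]\times[-\infty,\infty]^\NN$. We will often use the fact that a continuous function of $\gamma^N$ changes by $o(1)$, uniformly, when a bounded number of slopes change by a bounded amount.

For a function $G$ on $[0,T]\times\mc K\times[0,1]\times\bZ^\ZZ$ let $G_x=G(t,\gamma^N,\frac xN,\tau_xz)$ and
$$\PP^N(G)=\int_0^T\frac1N\sum_{x=1}^N\mu_t(G_x)\,dt,\qquad \MM^N(G)=\int_0^TN\sum_{x=1}^ND_x\mu_t(G_x)\,dt .$$
By (\ref{eq:reg}), adding the terms $x=-1,0$ would change $\MM^N$ by $o(1)$. We fix a subsequence along which $\PP^N\to\PP$ and $\MM^N\to\MM$ weakly. Write $\omega=(t,Y,\mathsf s,X)\in[0,T]\times\mc K$ and disintegrate
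$$\PP=\QQ(d\omega)\,du\,P_{\omega,u}(dz).$$
By (\ref{eq:CS}), in which $\mu^{[x]}$ may be replaced by $\mu$ thanks to Lemma \ref{lem:current}, we have $\MM=\xi\,\PP$ with
\begin{equation}
\label{eq:lsc}
k_*\,\PP(\xi^2)\le\liminf_{N\to\infty}\int_0^TI_N(\mu_t)\,dt .
\end{equation}
The same inequality shows that $\MM^N(G)\to\PP(\xi G)$ whenever $G$ is bounded and continuous $\PP$-a.e.

For $\QQ$-a.e. $\omega$ we have $Y=du\,Y_u$. The function $\alpha_0$ of a single slope takes the values $e^{\pm\beta}$, and we define $\la(u)=\la(\omega,u)\in[-\beta,\beta]$ by $e^{\la(u)}=Y_u(\alpha_0)$.

\begin{lem}
\label{lem:loceq}
For a.e. $(\omega,u)$, the measure $P_{\omega,u}$ is the product measure $\nu_{\la(u)}$, and $Y_u$ is its marginal.
\end{lem}

\begin{proof}
Let $G(\omega,u)$ be continuous and vanish for $u$ near $0$ and $1$. Let $g$ be local and continuous, and let $i\in\ZZ$. By (\ref{eq:reg}), $\mu_t^{(x+i)}(G_x\tau_xg)$ differs from the average of $\mu_t^{(y)}(G_x\tau_xg)$ over $x<y\le x+\ve N$ by at most $C\ve\sqrt{I_N(\mu_t)}$. Except for a bounded number of sites $y$, we have $\mu_t^{(y)}(G_x\tau_xg)=\mu_t(\alpha_yG_x\tau_xg)+o(1)$. In the limit,
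$$\Big|\,\PP\big[G\,\alpha_i\,g(\cdot-\delta_i)\big]-\PP\Big[G\,g\;\frac1\ve\int_u^{u+\ve}e^{\la}\Big]\Big|\le C\ve .$$
We let $\ve\to0$ and obtain $P_{\omega,u}[\alpha_i\,g(\cdot-\delta_i)]=e^{\la(u)}P_{\omega,u}[g]$. Thus the conditional law $\kappa$ of $z_i$ given the other slopes satisfies
$$\kappa(n+1)e^{\beta|n+1|}=e^{\la}\kappa(n)e^{\beta|n|},\qquad (e^{\pm\beta}-e^\la)\,\kappa(\pm\infty)=0 .$$
The only probability on $\bZ$ with these properties is $\nu_\la$, including when $\la=\pm\beta$. Finally $Y_u$ is the law of $z_0$ under $P_{\omega,u}$ by the definitions of $Y^N$ and $\PP^N$.
\end{proof}

From now on $\nu_\la(\xi)$ stands for $\int\xi(\omega,u,z)\,\nu_{\la(u)}(dz)$, and similarly for other functions.

\begin{prop}
\label{prop:boundary}
For $\QQ$-a.e. $\omega$ we have $\la-\bar\la\in H_0^2$ and $\la''=-\nu_\la(\xi)$.
\end{prop}

\begin{proof}
Let $m(u)=\int_0^u\nu_\la(\xi)$ and let $G(\omega)$ be continuous. Summing the $D_x\mu_t$ over $x<Nu$ we get
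\begin{equation}
\label{eq:m}
\int_0^TN\big(\mu_t^{[\lfloor Nu\rfloor]}-\mu_t\big)(G)\,dt\longrightarrow\QQ\big[G\,m(u)\big].
\end{equation}
Since $\mu^{[N+1]}=\mu$, it follows that $m(1)=0$.

Let $\phi\in C^1([0,1])$. We multiply the identity (\ref{eq:slope}) by $\phi(\frac xN)$, sum over $0\le x<N$ and integrate in time. We have $\mu^{(0)}=e^{\la_-}\mu$ and $\mu^{(N)}=e^{\la_+}\mu^{[N]}$. After a summation by parts, the left hand side therefore converges to
$$\QQ\Big[G\,\Big(\phi(0)e^{\la_-}-\phi(1)e^{\la_+}+\int_0^1\phi'e^{\la}\Big)\Big].$$
On the right hand side we cut the lattice into $n$ intervals of nearly equal length. In each of them we replace $\mu^{[x]}-\mu$ by its value at the left end. By (\ref{eq:reg}) the total error is at most $Cn^{-1/2}$. The average of $\phi(\frac xN)\alpha_{x+1}$ over an interval is, up to $o(1)$, a $\QQ$-a.e. continuous function of $Y^N$. Hence (\ref{eq:m}) applies, and as $N\to\infty$ and then $n\to\infty$ we find the limit $\QQ[G\int\phi\,m\,e^\la]$.

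We conclude that $e^\la$ is absolutely continuous, with derivative $-me^\la$ and boundary values $e^{\la_\pm}$. Thus $\la'=-m$, and $m$ vanishes at both ends.
\end{proof}

The energy grows only linearly with the slopes, so a few slopes could a priori carry a macroscopic part of $\pi^N$. The next lemma excludes this on the event $\mathsf G=\{\max_u|\la(u)|<\beta\}$.

\begin{lem}
\label{lem:walls}
For $\QQ$-a.e. $\omega\in\mathsf G$ we have $\mathsf s=\int_0^1\nu_\la(|z_0|)\,du<\infty$, and $X_i=\int_0^1\phi_i\,\varrho(\la)\,du$ for all $i$.
\end{lem}

\begin{proof}
See Appendix \ref{app:walls}.
\end{proof}

\begin{lem}
\label{lem:flux}
For every bounded measurable function $G$ of $(t,X,u,\la(u))$ which vanishes when $|\la(u)|=\beta$,
$$\PP(G\,k\,\xi)=-\PP\big(G\,\sigma(\la)\,\la''\big).$$
\end{lem}

\begin{proof}
We first show that $\xi(\omega,u,\cdot)$ is closed when $|\la(u)|<\beta$. Take $G$ and $g$ as in the proof of Lemma \ref{lem:loceq}. By Lemma \ref{lem:gen},
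$$D_x\mu\big(\nabla_{x+y}^*(G_x\tau_xg)\big)=D_{x+y}\mu\big(\nabla_x^*(G_x\tau_xg)\big).$$
Summing over $x$ and passing to the limit, we get $\PP[G\,\xi\,(\nabla_y^*g-\tau_{-y}\nabla_0^*g)]=0$, as required.

Next let $G(t,X,u)$ be a smooth function of $t$, $u$ and finitely many $\arctan X_i$, with compact support in $(t,u)\in(0,T)\times(0,1)$. For $\tilde g$ bounded and local let $U=N^{-3}\sum_xG_x\tau_x\tilde g$. Since $A_x$ changes $X_i^N$ by $O(N^{-2})$, we have
$$\nabla_xU=N^{-3}G_x\,\tau_xd\tilde g+O(N^{-4}),\qquad \partial_tU=O(N^{-2}).$$
The identity $\int_0^T\mu_t(\partial_tU+N^4L_NU)\,dt=0$ and (\ref{eq:gen}) then give $\MM^N(G\,k\,d\tilde g)\to0$.

We choose $\tilde g=g\,\chi(\ell^{-1}\sum_{y=1}^\ell z_y)$, with $g$ local and continuous and $\chi\in C_c^1(\RR)$. We set $\tilde g=0$ if one of $z_1,\dots,z_\ell$ is infinite. By Lemma \ref{lem:loceq}, $d\tilde g$ is continuous $\PP$-a.e., so $\PP(G\,k\,\xi\,d\tilde g)=0$. A jump conserves the sum of three consecutive slopes. It therefore changes only a bounded number of translates of the argument of $\chi$, each by $O(1/\ell)$. By the law of large numbers, $d\tilde g\to\chi(\varrho(\la))\,dg$ boundedly and $\PP$-a.e. as $\ell\to\infty$. Hence
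$$\PP\big[G\,\chi(\varrho(\la))\,k\,\xi\,dg\big]=0 .$$

Let $\bar\xi$ be the conditional expectation of $\xi$ given $(t,X,u,\la(u))$ and $z$. The law of $z$ given $(\omega,u)$ depends only on $\la(u)$. So for a.e. value of $(t,X,u,\la(u))$ with $|\la(u)|<\beta$, the function $\bar\xi$ satisfies the two assumptions of Proposition \ref{prop:sigma}. Thus $\nu_\la(k\bar\xi)=\sigma(\la)\nu_\la(\bar\xi)$, and Proposition \ref{prop:boundary} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hydro}}

Lemmas \ref{lem:current} and \ref{lem:entropy}, together with (\ref{eq:mom}), give (\ref{eq:adm}) and
$$\sup_{t\le T}\mu_t(S)\le CN .$$
The map $\rho\mapsto(\langle\rho,\phi_i\rangle)_i$ identifies $H^{-2}$ with $\ell^2$, and bounded sets of measures are relatively compact in $H^{-2}$. The laws $Q_t^N$ of $X^N$ under $\mu_t$ are thus tight on $\ell^2$. If $F$ is a smooth function of finitely many coordinates, with compact support in these coordinates, then
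$$\nabla_x\,F(X^N)=-N^{-3}\sum_i\partial_iF(X^N)\,\phi_i''(\tfrac xN)+O(N^{-4}).$$
By (\ref{eq:gen}) it follows that $|\frac d{dt}Q_t^N(F)|\le C\sqrt{I_N(\mu_t)}$. Along a subsequence, $Q_t^N$ converges for every $t$ to a weakly continuous family $Q_t$, and the results of Section \ref{sec:limit} apply. The marginal of $\QQ$ in $(t,X)$ is $dt\,Q_t$.

Since $\QQ(\mathsf s)<\infty$, we have $\int|\varrho(\la)|\,du\le\mathsf s<\infty$ a.e. The function $\la$ is Lipschitz, and $|\varrho(\la)|$ diverges like $(\beta-|\la|)^{-1}$. Hence $\mathsf G$ has full measure. By Lemma \ref{lem:walls}, $X$ is a.e. the sequence of coefficients of $\varrho(\la)$. In particular $\la$ is a Borel function of $X$, and so is
$$b_i(X)=-\int_0^1\sigma(\la)\,\la''\,\phi_i''\,du .$$
By (\ref{eq:lsc}) and Proposition \ref{prop:boundary}, $\|\la''\|_{L^2}$ is square integrable for $dt\,Q_t$. Formula (\ref{eq:gen}) and Lemma \ref{lem:flux} now give
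\begin{equation}
\label{eq:liouville}
Q_t(F)-Q_0(F)=\int_0^tQ_s\Big(\sum_ib_i\,\partial_iF\Big)\,ds .
\end{equation}
By a cutoff this extends to bounded cylinder functions with bounded gradient.

We use the superposition principle of \cite[Theorem 7.1]{AT}. It states that if a weakly continuous family of probabilities on $\RR^\NN$ satisfies (\ref{eq:liouville}), with each $b_i$ Borel and integrable for $dt\,Q_t$, then the $Q_t$ are the marginals of a random continuous path which solves $\dot X_i=b_i(X)$. By Fubini's theorem this path is almost surely a weak solution starting from $\rho_0$. This proves (ii), and (i) follows from Proposition \ref{prop:uniq}. \qed

\subsection{Proof of Fick's law}

Start the process from $z=0$ and let $\bar\mu_\tau$ be the average of its laws over the time interval $[0,\tau]$. For fixed $N$ the functional $J_N$ is bounded. By Lemma \ref{lem:entropy} and convexity,
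\begin{equation}
\label{eq:balance}
I_N(\mu)\le\theta J_N(\mu)+C_N/\tau
\end{equation}
for $\mu=\bar\mu_\tau$, and also for the evolution of $\bar\mu_\tau$ over any time $t\le1$.

If the process is positive recurrent, $\bar\mu_\tau$ converges to the stationary state, which therefore satisfies $I_N\le\theta J_N$. In this case we take the stationary state as initial law $\mu_0$. Otherwise $\bar\mu_\tau(S\le N^2)\to0$ as $\tau\to\infty$. In this case we take $\mu_0=\bar\mu_\tau$, with $\tau$ so large that $C_N/\tau\le1/N$ and $\mu_t(S\le N^2)\le1/N$ for $t\le1$.

In both cases (\ref{eq:balance}) and Lemma \ref{lem:current} give $I_N(\mu_t)\le C\theta^2+o(1)$ for $t\le1$. We apply Section \ref{sec:limit} with $T=1$, starting from an arbitrary subsequence. By (\ref{eq:JN}), (\ref{eq:lsc}) and Proposition \ref{prop:boundary},
\begin{equation}
\label{eq:limJ}
J:=\lim_{N\to\infty}\int_0^1J_N(\mu_t)\,dt=\PP(q''k\,\xi),\qquad k_*\,\PP\big((\la'')^2\big)\le k_*\,\PP(\xi^2)\le\theta J\le C\theta^2 .
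\end{equation}
The function $q''$ is affine, $\int(q'')^2=12$ and $\la-\bar\la\in H_0^2$. Hence, almost surely,
\begin{equation}
\label{eq:cubic}
-\int_0^1q''\la''=12\,\theta,\qquad \int_0^1(\la'')^2=12\,\theta^2+\int_0^1(\la''-\bar\la'')^2 .
\end{equation}

If $k\equiv1$, then $J=-\PP(q''\la'')=12\theta$. Comparing (\ref{eq:limJ}) with (\ref{eq:cubic}), we see that $\la=\bar\la$ almost surely. In particular $\QQ(\mathsf G)=1$.

For general $k$, the boundary conditions give $\max|\la-\la_+|\le\|\la''\|_{L^2}$. Thus $\QQ(\max|\la-\la_+|^2)\le C\theta^2$, and $\QQ(\mathsf G^c)\le C\theta^2<1$ when $\la_\pm$ are close to $\la_0$. By Lemma \ref{lem:flux} and (\ref{eq:cubic}),
$$J-12\sigma(\la_0)\theta=\PP\big[\one_{|\la|<\beta}\,q''\,(\sigma(\la_0)-\sigma(\la))\,\la''\big]+\PP\big[\one_{|\la|=\beta}\,q''\,(k\xi+\sigma(\la_0)\la'')\big].$$
Since $\sigma$ is bounded and continuous, the Cauchy-Schwarz inequality and (\ref{eq:limJ}) show that both terms are $o(|\theta|)$ as $\la_\pm\to\la_0$, uniformly in the choice of the subsequence.

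In the two situations $\QQ(\mathsf s<\infty)>0$ by Lemma \ref{lem:walls}. Along a subsequence of values of $N$ for which the process is not positive recurrent, we would have $\mathsf s=\infty$ almost surely. Hence the process is positive recurrent for $N$ large, and $J_N(\mu_t)=N^3\langle j_0\rangle_N$. This proves the statements on the current. Finally, for $k\equiv1$ we have shown that $Y^N\to du\,\nu_{\bar\la}$ and $S/N\to\int\nu_{\bar\la}(|z_0|)\,du$ in probability. Truncating the slopes, we deduce the convergence of the profile. Theorem \ref{thm:Fick} is proved. \qed

\subsection{Proof of Theorem \ref{thm:rough}}

In this subsection $L$ is the generator on $\TT_N^d$, the map $A_x$ adds an atom at $x$, and $\mu^{[x]}(G)=\mu(a_x\,G\circ A_x^{-1})$ as before. Let $\mu_t$ be the law at time $N^4t$ and fix $T$.

\smallskip
\emph{A priori bounds.} Let $g_t(u)$ be a function whose space derivatives of all orders are Lipschitz in $(t,u)$. Let $v_x$ be the discrete Laplacian of $N^2g_t(\cdot/N)$, which converges uniformly to $\Delta g_t$. A direct computation gives
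\begin{equation}
\label{eq:quad}
L\ \frac12\sum_x\big(h_x-N^2g_t(\tfrac xN)\big)^2=\sum_xa_x\,(w_x+2d-v_x).
\end{equation}
Each term on the right is at most $C-\frac12a_x(1+|w_x|)$. So the process does not explode, and Dynkin's formula holds as an inequality. Taking $g=0$ and using $\sum_xw_x=0$, we get
\begin{equation}
\label{eq:apriori}
\sup_{t\le T}\EE\|h_t^N\|_{L^2}^2+\int_0^TN^{-d}\sum_x\mu_t\big[(1+a_x)(1+|w_x|)\big]\,dt\le C .
\end{equation}

The process is reversible for the Gibbs measure with fixed $\sum_xh_x$. Keeping only the edges of a spanning tree shows that the partition function is at most $e^{CN^d}$. Since $h_0^N$ converges in $L^2$, the initial energy is $o(N^{d+4})$, and so is the initial relative entropy. The entropy bounds the time integral of the Dirichlet form of the square root of the density, that is,
$$N^4\int_0^T\sum_{\{x,y\}}\sum_h\Big(\sqrt{\mu_t^{[x]}(h)}-\sqrt{\mu_t^{[y]}(h)}\Big)^2dt=o(N^{d+4}).$$
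With (\ref{eq:apriori}) this gives
\begin{equation}
\label{eq:palm}
\int_0^TN^{-d}\sum_{\{x,y\}}\|\mu_t^{[x]}-\mu_t^{[y]}\|\,dt\longrightarrow0 .
\end{equation}

\smallskip
\emph{Local equilibrium.} By (\ref{eq:apriori}) we may assume that $\EE h^N$ converges weakly in $L^2((0,T)\times\TT^d)$ to some $\hat h$. We may also assume that the measures
$$G\mapsto\int_0^TN^{-d}\sum_x\mu_t\big[G(t,\tfrac xN,\tau_xw)\big]\,dt$$
on $[0,T]\times\TT^d\times\ZZ^{\ZZ^d}$ converge weakly to a measure $\PP$, which is invariant under the shifts of $w$. The rate $a_0$ and the negative part of $w_0$ are uniformly integrable along this sequence. Let $\mathsf a>0$ and $\mathsf w$ be the ergodic averages of $a_x$ and $w_x$ under $\PP$. They are not affected by the maps $A_x$.

By (\ref{eq:palm}), $\PP(a_x\,G\circ A_x^{-1})$ does not depend on $x$ when $G$ is bounded, continuous and local. Averaging over $x$ in a large box we obtain
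\begin{equation}
\label{eq:gibbs}
\PP\big(a_x\,G\circ A_x^{-1}\big)=\PP(\mathsf a\,G).
\end{equation}
This is an identity between measures, so it holds for all $G\ge0$. Let $B$ be a cube and $\chi=\pm\one_B$. Iterating (\ref{eq:gibbs}) or its inverse, we get
$$\PP\big[e^{\mc H(h)-\mc H(h-\chi)}\,\big|\,t,u,\mathsf a,\mathsf w\big]=\mathsf a^{\pm|B|},\qquad \mc H(h)-\mc H(h-\chi)=\mp\beta\sum_{x\in B}w_x-\frac\beta2|\partial B| ,$$
where $|\partial B|$ is the number of edges leaving $B$. We apply Jensen's inequality with both signs and let $B$ increase to $\ZZ^d$. This gives $\mathsf a=e^{-\beta\mathsf w}$.

\smallskip
\emph{Conclusion.} By (\ref{eq:gibbs}) and the convexity of the exponential,
$$\PP\big[a_0(w_0+2d-\Delta g)\big]=\PP\big[e^{-\beta\mathsf w}(\mathsf w-\Delta g)\big]\le\int_0^T\mc J(g_t)\,dt-\beta^{-1}\PP\big[e^{-\beta\mathsf w}\big].$$
For smooth $\phi(t,u)\ge0$, a summation by parts and Fatou's lemma give $\iint\hat h\,\Delta\phi\ge\PP(\phi\,\mathsf w)$. Since $-\phi\,\mathsf w-\beta^{-1}(\phi\log\phi-\phi)\le\beta^{-1}e^{-\beta\mathsf w}$, we deduce from (\ref{eq:J}) that $\int_0^T\mc J(\hat h_t)\,dt\le\beta^{-1}\PP[e^{-\beta\mathsf w}]$. The terms on the right of (\ref{eq:quad}) are bounded above, so we can pass to the limit in Dynkin's inequality:
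\begin{equation}
\label{eq:evi}
\begin{split}
\limsup_{N\to\infty}\frac12\EE\|h_T^N-g_T\|_{L^2}^2&\le\frac12\|\mathsf h_0-g_0\|_{L^2}^2\\
&+\int_0^T\big[\mc J(g_t)-\mc J(\hat h_t)+\langle\partial_tg_t,g_t-\hat h_t\rangle\big]\,dt .
\end{split}
\end{equation}

Let $\mathsf h'$ be the gradient flow issued from a smooth function, and let $g$ be a mollification of $\mathsf h'$ in space. Then $\mc J(g_t)\le\mc J(\mathsf h_t')$ by convexity. Since $-\partial_t\mathsf h'\in\partial\mc J(\mathsf h')$, the integral in (\ref{eq:evi}) has a nonpositive upper limit as the mollification is removed. Hence
$$\limsup_{N\to\infty}\EE\|h_T^N-\mathsf h_T'\|_{L^2}^2\le\|\mathsf h_0-\mathsf h_0'\|_{L^2}^2 .$$
We let $\mathsf h_0'\to\mathsf h_0$ and use the contraction property of the flow. \qed

\appendix

\section{Identities for the generator}

\begin{lem}
\label{lem:gen}
Let $\mu$ be a probability on $\Omega_N$ and let $G$ be bounded. Then
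\begin{equation}
\label{eq:gen}
\mu(L_NG)=-\sum_{x=-1}^ND_x\mu(k_x\nabla_xG),\qquad \mu(W_x)=-D_x\mu(k_x),
\end{equation}
and for $0\le x<N$
\begin{equation}
\label{eq:slope}
\mu^{(x)}(G)-\mu^{(x+1)}(G)=(\mu^{[x]}-\mu)\big(\alpha_{x+1}\,G(\cdot-\delta_{x+1})\big).
\end{equation}
Moreover $D_x\mu(\nabla_y^*G)=D_y\mu(\nabla_x^*G)$ and $(\mu/\nu^N)\circ A_x=e^{-\theta p_x}\mu^{[x]}/\nu^N$.
\end{lem}

\begin{proof}
The two terms of index $x$ in $L_NG$ have expectations $\mu^{[x]}(k_x\nabla_xG)$ and $-\mu^{[x+1]}(k_x\nabla_xG)$. The formula for $W_x$ is obtained in the same way. Since $\bar\alpha_{x+1}(z)\,\alpha_{x+1}(z+\delta_{x+1})=1$, we have $\mu^{[x]}(\alpha_{x+1}G(\cdot-\delta_{x+1}))=\mu^{(x)}(G)$, which is (\ref{eq:slope}).

The operators $G\mapsto a_x\,G\circ A_x^{-1}$ commute, because they are conjugate by $e^{\mc H}$ to translations of the heights. As $D_x\mu(G)=\mu(\nabla_x^*G)$, the third claim follows. Finally $\mu^{[x]}(z)=\mu(A_xz)\,a_x(A_xz)$, and for $\mu=\nu^N$ this equals $e^{\theta p_x}\nu^N(z)$.
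\end{proof}

\section{Proof of Lemma \ref{lem:closed}}
\label{app:closed}

We write $\nu=\nu_\la$, and in this appendix $\|\cdot\|$ is the norm of $L^2(\nu)$. A translation by $w\in\ZZ^\ZZ$ with $\sum|w_x|\le C$ multiplies $\nu$ by a density which is bounded above and below. We use this without further comment. We call $\sum w_x$ the charge and $\sum xw_x$ the moment of $w$.

Let $d_x=\delta_x-\delta_{x+1}$. The vectors $e_b=d_{b-1}-d_b$ form a basis of the group $\Gamma$ of finitely supported vectors with zero charge and zero moment. Set $\Xi(z+d_x,z+d_{x+1})=\tau_x\xi(z)$. The closedness of $\xi$ says that these increments add up to zero around each elementary square. They therefore extend, for a.e. $z$, to a function $\Xi(z,z+w)$, $w\in\Gamma$, such that $\Xi(z,z')+\Xi(z',z'')=\Xi(z,z'')$.

Let $\zeta_b=\Xi(\cdot,\cdot+e_b)$ and $\partial_bG=G(\cdot+e_b)-G$. It is enough to find, for each $\delta>0$, an integer $L\ge2$ and a bounded local $G$ such that
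\begin{equation}
\label{eq:goal}
\sum_{b\in\ZZ}\|\partial_bG-\one_{0<b<L}\,\zeta_b\|\le\delta L .
\end{equation}
Indeed $g=G/(L-1)$ then satisfies $\|dg-\xi\|\le C\delta$, by translation invariance.

\smallskip
\emph{Step 1: sublinear increments.} We have $\Xi(z+d_x,z+d_y)=\sum_{x\le i<y}\tau_i\xi(z)$ and $\nu(\xi)=0$. By the mean ergodic theorem there is $\ve(\ell)$ decreasing to $0$ such that
\begin{equation}
\label{eq:sub1}
\|\Xi(\cdot,\cdot+d_y-d_x)\|\le\ve(\ell)\,\ell\qquad\text{if }|x-y|\le\ell .
\end{equation}
Let $w\in\Gamma$ have $\sum|w_x|\le C$ and a support of diameter at most $\ell$. Its negative part can be turned into its positive part in at most $C\ell$ steps, each of which moves one unit one site to the right and another unit one site to the left. Hence
\begin{equation}
\label{eq:sub2}
\|\Xi(\cdot,\cdot+w)\|\le C\,\ve(\ell)\,\ell^2 .
\end{equation}

\smallskip
\emph{Step 2: counters.} Fix a large constant $A$. Let $L=8^n$ and $B=\{0,\dots,L\}$. Below, $o(\cdot)$ refers to $n\to\infty$ with $A$ fixed, and $C$ does not depend on $A$. For $0\le j\le n$ set
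$$r_j=8^j,\qquad \ell_j=2^n4^j,\qquad t_j=2^{(n-j)/8}.$$
These scales are chosen so that
\begin{equation}
\label{eq:scales}
\sum_j\frac{\ell_j^2}{r_j}\le2L,\qquad \sum_jt_j^2\sqrt{\frac{r_j}{\ell_j}}\le C,\qquad \sum_jr_j^{-3/2}\,t_j^{-40}\le CL^{-3/2}.
\end{equation}
Also $t_j\sqrt{r_j}\to\infty$ and $t_j/\sqrt{\ell_j}\to0$, uniformly in $j$.

Let $\chi_j^+$ vanish outside $(0,L+r_j)$, equal $1$ at $L$, and be affine on $[0,L]$ and on $[L,L+r_j]$. Let $\chi_j^-(x)=\chi_j^+(L-x)$ and $\chi_{n+1}^\pm=0$. Define $Z_j^\pm=\sum_x\chi_j^\pm(x)z_x$. The restriction $z_B$ of $z$ to $B$ has charge $Q=Z_0^-+Z_0^+$ and moment $P=LZ_0^+$. Moreover
\begin{equation}
\label{eq:kinks}
\partial_bZ_j^\pm=0\ \text{ for }0<b<L,\qquad \sum_b|\partial_bZ_j^\pm|\le C/r_j .
\end{equation}
Let $m_j^\pm=\nu(Z_j^\pm-Z_{j+1}^\pm)$ and
$$\mc N_j^\pm=\frac{|Z_j^\pm-Z_{j+1}^\pm-m_j^\pm|}{t_j\sqrt{r_j}},\qquad \mc W_i=\Big\{\max_{j,\pm}\mc N_j^\pm\le iA\Big\}.$$
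The numerator is a centered sum of $O(r_j)$ independent terms, so that $\nu[(\mc N_j^\pm)^{80}]\le Ct_j^{-80}$. For $n$ large, a bounded perturbation of an element of $\mc W_i$ lies in $\mc W_{i+1}$.

With $U$ uniform on $[0,1)$, define the integers
$$y_j^+=\lfloor Z_j^++U\rfloor,\qquad y_j^-=\lceil Z_j^--U\rceil,\qquad c_j^\pm=y_j^\pm-y_{j+1}^\pm-\lfloor m_j^\pm\rfloor,\qquad R=P-Ly_0^+ .$$
We have $y_0^-+y_0^+=Q$ and $|R|\le L$.

\smallskip
\emph{Step 3: stores.} The store $(j,\pm)$ has labels $s\in[\ell_j,2\ell_j)$. To the label $s$ corresponds the vector
$$u_s^-=2\delta_{-s}-\delta_{-2s}\qquad\text{or}\qquad u_s^+=2\delta_{L+s}-\delta_{L+2s}.$$
All these vectors have disjoint supports, outside $B$, and charge $1$. The moment is $0$ for $u_s^-$ and $L$ for $u_s^+$, whatever the value of $s$.

Let $\eta$ be an independent sample of $\nu$. Call a label full if $\eta$ equals $u_s^\pm$ on the support of this vector, and empty if $\eta$ vanishes there. In a given store let $\mathsf K$ be the number of full labels, and $\mathsf M$ the number of labels which are full or empty. Given the set of these $\mathsf M$ labels, they are full independently with a fixed probability $\mathsf p\in(0,1)$. By Chebyshev's inequality, for $C$ and $n$ large, with probability at least $1/2$ all the stores satisfy
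$$\mathsf M\ge\ell_j/C,\qquad |\mathsf K-\mathsf p\mathsf M|\le Ct_j\sqrt{\ell_j}.$$
We condition $\eta$ on this event. In each store we order the $\mathsf M$ labels uniformly at random, subject to the full ones coming first. We also choose $a$ uniformly in $\{4L+1,\dots,5L\}$. We write $E$ for the expectation over $\eta$, the orderings, $a$ and $U$.

Define a configuration $\Theta$ as follows. On $B$ it equals $z$. Outside $B$ we start from $\eta$. In the store $(j,\pm)$ we make the first $\mathsf K-c_j^\pm$ of the ordered labels full and the others empty. We then add $\delta_a-\delta_{a+R}$. This makes sense for any $z_B$ and any integers $y$ with $y_0^-+y_0^+=Q$ and $y^\pm_{n+1}=0$, provided that $|c_j^\pm|\le5At_j\sqrt{r_j}$ and $|R|\le3L$. The quantities
$$Q-\sum_j(c_j^++c_j^-)\qquad\text{and}\qquad P-L\sum_jc_j^+-R$$
are constants. Hence, for fixed $\eta$, orderings and $a$, any two configurations $\Theta$ differ by an element of $\Gamma$.

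The ratio of two consecutive binomial weights, at $i$ and $i+1$, is $1+O((|i-\mathsf p\mathsf M|+1)/\mathsf M)$. Shifting $\mathsf K$ by $c_j^\pm$ therefore changes its weight by a factor at most $\exp(CA^2t_j^2\sqrt{r_j/\ell_j})$. By (\ref{eq:scales}) the product of these factors is bounded. Thus, given $z_B$, $y$ and $a$, the law of $\Theta$ outside $B$ has density at most $C_A$ with respect to $\nu$.

Given $\Theta$ as well, the last full label of a store is uniform among the full ones, and the first empty label is uniform among the empty ones. Both sets have at least $\ell_j/C$ elements. So the bound $C_A$ also holds for the joint law of $\Theta$, of one such label in each of at most two stores, and of $a+R$. Here the reference measure is the product of $\nu$, of the uniform laws on the labels, and of the uniform law on $\{L+1,\dots,8L\}$.

\smallskip
\emph{Step 4: a primitive.} For $z\in\mc W_4$ let $\Theta(z)$ be the configuration built with the integers of Step 2. Fix $z^*\in\mc W_4$ and set
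$$G_0(z)=E\ \Xi\big(\Theta(z^*),\Theta(z)\big).$$
The expectation exists because $\Theta(z)-\Theta(z^*)$ takes finitely many values. The function $G_0$ depends only on the slopes in $[-L,2L]$. We claim that
\begin{equation}
\label{eq:G0}
\sum_b\big\|\one_{\mc W_3}\big(\partial_bG_0-\one_{0<b<L}\,\zeta_b\big)\big\|=o(L).
\end{equation}

For $0<b<L$, adding $e_b$ does not change the counters, so $\partial_bG_0(z)=E\,\zeta_b(\Theta(z))$. The corresponding term is at most $C_A\|\zeta_b-\nu(\zeta_b|z_B)\|$. By martingale convergence these terms add up to $o(L)$.

For the other values of $b$ we go from $\Theta(z)$ to $\Theta(z+e_b)$ by elementary changes of $(z_B,y)$. Each change adds to $\Theta$ a vector $w\in\Gamma$ with $\sum|w_x|\le C$, which is determined by at most two labels and by $a+R$. By Step 3, given $z$ and $U$, the expectation of $|\Xi(\Theta,\Theta+w)|$ is bounded by a function of $z_B$ alone, whose norm is at most $C_A\max_w\|\Xi(\cdot,\cdot+w)\|$. We call this norm the cost of the change. There are four kinds of changes, together with their inverses. Their costs follow from (\ref{eq:sub1}) and (\ref{eq:sub2}), and are uniform in $j$ since $\ell_0\to\infty$.
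\begin{enumerate}[(a)]
\item Increase $y_j^\pm$ by $1$, for some $j\ge1$. A unit passes between the stores $(j,\pm)$ and $(j-1,\pm)$. The cost is $o(\ell_j^2)$.
\item Increase $y_0^+$ and decrease $y_0^-$ by $1$. A unit passes between the stores $(0,+)$ and $(0,-)$, and $R$ changes by $L$. The cost is $o(L^2)$.
\item Add $\delta_x$ to $z_B$, with $x\in\{0,1\}$, and increase $y_0^-$ by $1$. Then $w=\delta_0-u_s^-$ if $x=0$. If $x=1$, then $R$ changes by $1$ and $w$ contains in addition a vector of the form $d_i-d_{i'}$. The cost is $o(\ell_0^2+L)=o(L)$.
\item Add $\delta_x$ to $z_B$, with $x\in\{L-1,L\}$, and increase $y_0^+$ by $1$. In the same way, the cost is $o(L)$.
\end{enumerate}
The last three kinds occur only for $b\in\{-1,0,L,L+1\}$. For each of these, at most three changes (c) or (d) are needed. They account for the variation of $Z_0^+$ up to an error of at most $1/L$. A change (b) is therefore needed only for a set of values of $U$ of measure at most $1/L$. The mean number of changes (a) is $|\partial_bZ_j^\pm|$. By (\ref{eq:kinks}) and (\ref{eq:scales}), the total is $o(L+\sum_j\ell_j^2/r_j)=o(L)$. This proves (\ref{eq:G0}).

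Next, for $-L\le y\le2L$ we have $G_0(z+d_y)-G_0(z)=\sum_{b=y+1}^{2L+1}\partial_bG_0(z+d_b)$. By (\ref{eq:G0}) and (\ref{eq:sub1}), this difference, evaluated at $z+\delta_{y+1}$, has norm $o(L)$ on $\mc W_2$. We sum over $x\le y\le2L$ and obtain, uniformly in $x$,
\begin{equation}
\label{eq:glauber}
\big\|\one_{\mc W_2}\big(G_0(\cdot+\delta_x)-G_0\big)\big\|=o(L^2).
\end{equation}

\smallskip
\emph{Step 5: truncation.} Let $\varphi$ be the product over $(j,\pm)$ of the functions $\min\{1,(2-\mc N_j^\pm/A)_+\}$. It equals $1$ on $\mc W_1$ and vanishes outside $\mc W_2$. The moment bound on $\mc N_j^\pm$, (\ref{eq:kinks}) and (\ref{eq:scales}) give
\begin{equation}
\label{eq:cut}
\nu(\varphi<1)\le\frac C{A^2},\qquad \sum_x\big(\varphi(\cdot+\delta_x)-\varphi\big)^2\le\frac C{A^2},\qquad \sum_b\|\partial_b\varphi\|\le CL^{-3/2}.
\end{equation}
For the second bound we used that $\sum_x(\chi_j^\pm-\chi_{j+1}^\pm)^2\le Cr_j$ and $\sum_jt_j^{-1}\le C$. For the third we used that a factor of $\varphi$ can vary only where $\mc N_j^\pm\ge A/2$, an event of probability at most $Ct_j^{-80}$.

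We subtract a constant from $G_0$ so that it has median $0$ under $\nu(\cdot\,|\,\varphi>0)$. Let $\kappa>0$. On $\mc W_4$ let $\psi$ be $G_0/\kappa$ truncated to $[-1,1]$, and let $\psi=0$ elsewhere. Then $\varphi\psi$ has median $0$, so that $\|\varphi\psi\|^2\le2\,\mathrm{Var}(\varphi\psi)$. The two-sided geometric law satisfies a Poincar\'e inequality. By tensorization, $\mathrm{Var}(f)\le C\sum_x\|f(\cdot+\delta_x)-f\|^2$ for bounded local $f$. Hence (\ref{eq:glauber}) and (\ref{eq:cut}) give
$$\|\varphi\psi\|^2\le o(L^5)\,\kappa^{-2}+CA^{-2}.$$
We choose $\kappa=o(L^{5/2})$ such that the first term tends to $0$. The event $\mc B=\{\varphi<1\}\cup\{|\psi|=1\}$ then has probability at most $CA^{-2}+o(1)$.

We take $G=\kappa\varphi\psi$. For every $b$,
$$|\partial_bG|\le\one_{\mc W_2}|\partial_bG_0|+\kappa\,|\partial_b\varphi| .$$
By (\ref{eq:G0}) and (\ref{eq:cut}), the terms of (\ref{eq:goal}) with $b\notin(0,L)$ add up to $o(L)$. For $0<b<L$ we have $\partial_b\varphi=0$, and $\partial_bG=\partial_bG_0$ outside $\mc B_b=\mc B\cup(\mc B-e_b)$. Therefore
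$$\|\partial_bG-\zeta_b\|\le\|\one_{\mc W_2}(\partial_bG_0-\zeta_b)\|+2\,\|\one_{\mc B_b}\zeta_b\| .$$
The variables $\zeta_b$ have a common square integrable law, and $\nu(\mc B_b)\le CA^{-2}+o(1)$. Taking first $A$ and then $n$ large, we obtain (\ref{eq:goal}). \qed

\section{Proof of Lemma \ref{lem:walls}}
\label{app:walls}

Fix integers $K,n\ge1$. Let $U_x^\pm=(\pm z_x-K)_+/(N+S)$ and $R_K^\pm=\sum_xU_x^\pm\le1$. For every $y$ we have
$$\mu^{(x)}(U_x^+)\ge e^\beta\,\mu\Big(U_x^+-\frac{\one_{z_x>K}}{N+S}\Big),\qquad \mu^{(y)}(U_x^+)\le\Big(1+\frac2N\Big)\,\mu(\alpha_yU_x^+),$$
$$\mu^{(x)}(U_x^-)\le e^{-\beta}\,\mu\Big(U_x^-+\frac{\one_{z_x\le-K}}{N+S}\Big),\qquad \mu^{(y)}(U_x^-)\ge\Big(1-\frac1N\Big)\,\mu(\alpha_yU_x^-).$$
Cut $\{1,\dots,N\}$ into $n$ intervals $B$ of nearly equal length, and let $\alpha_B$ be the average of $\alpha_y$ over $B$. If $x$ and $y$ lie in the same interval, (\ref{eq:slope}) and the bound $N|\mu^{[i]}-\mu|\le M$ give
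$$\big|\mu^{(x)}(U_x^\pm)-\mu^{(y)}(U_x^\pm)\big|\le\frac Cn\,M(U_x^\pm)+\frac{C\|M\|}{N^2}.$$
We average over $y$ and sum over $x$. Since $\sum_x\one_{|z_x|\ge K}\le S/K$, Lemma \ref{lem:current} gives
$$\mu\Big[R_K^+\min_B(e^\beta-\alpha_B)+R_K^-\min_B(\alpha_B-e^{-\beta})\Big]\le\frac CK+\frac CN+C\Big(\frac1n+\frac1N\Big)\sqrt{I_N(\mu)} .$$

The sum $R_K^++R_K^-$ is the value at $\gamma^N$ of the continuous function
$$R_K=\frac{\mathsf s-Y(|z_0|\wedge K)}{1+\mathsf s},$$
which equals $1$ when $\mathsf s=\infty$. We integrate in time, let $N\to\infty$ and then $n\to\infty$. This gives
$$\QQ\big[(\beta-\max|\la|)\,R_K\big]\le C/K .$$
As $R_K$ decreases with $K$, it tends to $0$ a.e. on $\mathsf G$. This means that $\mathsf s=Y(|z_0|)<\infty$. Finally, $X_i$ differs from the integral against $Y$ of $\phi_i$ times the slope truncated at $\pm K$ by at most $\|\phi_i\|_\infty(\mathsf s-Y(|z_0|\wedge K))$. Letting $K\to\infty$ and using Lemma \ref{lem:loceq} ends the proof. \qed

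\begin{thebibliography}{KDM}

\bibitem[Al]{Al} G. Allaire, Homogenization and two-scale convergence, SIAM J. Math. Anal. 23 (1992).

\bibitem[AT]{AT} L. Ambrosio and D. Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, Anal. PDE 7 (2014).

\bibitem[BS]{BS} K. Bannai and M. Sasada, Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice, arXiv:2111.08934.

\bibitem[BJ]{BJ} C. Bernardin and B. Jim\'enez Oviedo, Fractional Fick's law for the boundary driven exclusion process with long jumps, ALEA 14 (2017).

\bibitem[Br]{Br} H. Br\'ezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem[ELS]{ELS} G. Eyink, J. L. Lebowitz and H. Spohn, Hydrodynamics of stationary non-equilibrium states for some stochastic lattice gas models, Comm. Math. Phys. 132 (1990).

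\bibitem[GLL]{GLL} Y. Gao, J.-G. Liu and X. Y. Lu, Gradient flow approach to an exponential thin film equation: global existence and latent singularity, ESAIM Control Optim. Calc. Var. 25 (2019).

\bibitem[GLN]{GLN} A. Gromov, A. Lucas and R. M. Nandkishore, Fracton hydrodynamics, Phys. Rev. Research 2 (2020).

\bibitem[GPV]{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, Comm. Math. Phys. 118 (1988).

\bibitem[HLR]{HLR} J. H. Han, E. Lake and S. Ro, Scaling and localization in multipole-conserving diffusion, Phys. Rev. Lett. 132 (2024).

\bibitem[Ka]{Ka} A. Katsevich, The local equilibrium state of a crystal surface jump process in the rough scaling regime, Multiscale Model. Simul. 20 (2022).

\bibitem[KL]{KL} C. Kipnis and C. Landim, \emph{Scaling limits of interacting particle systems}, Springer, 1999.

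\bibitem[KLO]{KLO} C. Kipnis, C. Landim and S. Olla, Macroscopic properties of a stationary non-equilibrium distribution for a non-gradient interacting particle system, Ann. Inst. H. Poincar\'e Probab. Statist. 31 (1995).

\bibitem[KDM]{KDM} J. Krug, H. T. Dobbs and S. Majaniemi, Adatom mobility for the solid-on-solid model, Z. Phys. B 97 (1995).

\bibitem[MW]{MW} J. L. Marzuola and J. Weare, Relaxation of a family of broken-bond crystal-surface models, Phys. Rev. E 88 (2013).

\bibitem[Mu]{Mu} W. W. Mullins, Theory of thermal grooving, J. Appl. Phys. 28 (1957).

\bibitem[Ni]{Ni} T. Nishikawa, Hydrodynamic limit for the Ginzburg-Landau $\nabla\phi$ interface model with a conservation law, J. Math. Sci. Univ. Tokyo 9 (2002).

\bibitem[Sa]{Sa} A. Savu, Hydrodynamic scaling limit of continuum solid-on-solid model, J. Appl. Math. (2006).

\bibitem[Sh]{Sh} A. Shapira, A Thomson-type variational principle for diffusion coefficients, arXiv:2606.04636.

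\bibitem[Sp]{Sp} H. Spohn, Surface dynamics below the roughening transition, J. Phys. I France 3 (1993).

\bibitem[Va]{Va} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in \emph{Asymptotic problems in probability theory}, Pitman Res. Notes Math. Ser. 283, 1993.

\end{thebibliography}

\end{document}
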